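\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\sW}{\mathsf W}
\newcommand{\sT}{\mathsf T}
\newcommand{\fb}{\mathfrak b}
\newcommand{\uX}{\underline X}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Vacuum black holes ringing down to Schwarzschild--anti-de Sitter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Einstein vacuum equations with negative cosmological constant and reflecting boundary conditions in dimension $3+1$. We prove that every finite sum of decaying quasinormal modes of a Schwarzschild--AdS black hole, taken with small amplitude, is the leading term of an exact solution. This solution exists for all positive times and is smooth up to the conformal boundary and across the event horizon. The mass is arbitrary and the damping rate may be arbitrarily small. We also construct global solutions which converge to Schwarzschild--AdS, but at no exponential rate.
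\end{abstract}
\maketitle

\section{Introduction}
Consider the Einstein vacuum equations with negative cosmological constant
\begin{equation}\label{EVE}
\Ric(g)+3g=0
\end{equation}
in dimension $3+1$. In ingoing coordinates, with $x=1/r$, the Schwarzschild--anti-de Sitter (AdS) black hole of mass $M>0$ is the solution
\[
g_0=x^{-2}\bar g_0,\qquad \bar g_0=-F(x)\,dv^2-2\,dv\,dx+\sigma,\qquad F(x)=1+x^2-2Mx^3,
\]
where $\sigma$ is the round metric of $S^2$. Its horizon is located at the only positive zero $x_+$ of $F$, and we set $\kappa=-F'(x_+)/2>0$. We fix $x_0>x_+$ and $0<\eta<2/\max_{[0,x_0]}F$. The function $t=v+\eta x$ then has spacelike level sets, and we work on
\[
\cM=[0,\infty)_t\times[0,x_0]_x\times S^2,\qquad \cI=\{x=0\},\qquad \Sigma=\{x=x_0\}.
\]
Here $\cI$ is the conformal boundary and $\Sigma$ is a spacelike hypersurface inside the black hole. Norms are taken with respect to $dt^2+dx^2+\sigma$.

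A \emph{reflecting solution} is a smooth Lorentzian metric $\bar g$ on $\cM$ which induces $-dt^2+\sigma$ on $\cI$ and such that $x^{-2}\bar g$ solves \eqref{EVE} for $x>0$. If $\bar g$ is uniformly close to $\bar g_0$, no signal from a neighbourhood of $\Sigma$ reaches $\cI$, so that $\cM$ contains a black hole region and its event horizon. The radiation is recorded on $\cI$ by the stress tensor
\[
\sT=-\tfrac23\,x^{-1}W(\cdot,n,\cdot,n)\big|_{\cI},
\]
where $W$ is the Weyl tensor of $\bar g$ and $n$ is the unit normal. For $\bar g_0$ it equals $\sT_0=\frac{2M}3(2dt^2+\sigma)$.

The local theory of this boundary value problem is due to Friedrich \cite{Fr}, see also \cite{EK}. Little is known about large times. Graf and Holzegel \cite{GH1,GH3} proved that linearized perturbations of $g_0$ decay logarithmically, and in general no faster. Nonlinear instability was conjectured in \cite{HS} and disputed in \cite{DHMS}; Kehle and Moschidis \cite{KM} recently proved norm inflation for a scalar model. A more basic question is whether \emph{any} reflecting solution remains dynamical for all time and settles down to $g_0$. For zero cosmological constant, the corresponding question was answered by Dafermos, Holzegel and Rodnianski.

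\begin{theorem}[\cite{DHR}]\label{thmDHR}
There exist dynamical solutions of $\Ric(g)=0$, of any prescribed finite regularity, which settle down to a given Kerr black hole. They arise from data on the event horizon and at null infinity which decay at a sufficiently fast exponential rate.
\end{theorem}

In the AdS setting, the closest result is due to Hood and concerns a scalar equation.

\begin{theorem}[\cite{Ho}]\label{thmHood}
On a fixed Kerr--AdS exterior, a class of semilinear Klein--Gordon equations with Dirichlet conditions has future global solutions with prescribed data on the event horizon, provided that these data decay at a sufficiently fast exponential rate.
\end{theorem}

The extension to \eqref{EVE} is left to future work in \cite{Ho}. It is also pointed out there that the method cannot treat slower decay, because of the blueshift met when solving backwards. The Robinson--Trautman solutions do converge to $g_0$ \cite{BP}, but their boundary metric is in general not conformally flat \cite{BS}, so they are not reflecting. In this paper we answer the question for \eqref{EVE} itself, with no restriction on the decay rate.

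Let $L$ be the linearization of $\bar g\mapsto\Ric(x^{-2}\bar g)+3x^{-2}\bar g$ at $\bar g_0$. We use it in the Bondi gauge, that is, on the space $\mathcal H$ of smooth symmetric tensors such that, in the coordinates $(v,x)$ and with $A,B$ denoting indices on $S^2$,
\[
h_{xx}=h_{xA}=\sigma^{AB}h_{AB}=0,\qquad h=O(x^3).
\]
For $h\in\mathcal H$, let $\mathsf t(h)$ be the trace-free part of the tensor induced by $x^{-3}h$ on $\cI$. An \emph{exponential polynomial} is a finite sum of tensors $v^je^{\lambda v}f$, where $f$ is smooth, independent of $v$, and contains finitely many spherical harmonics. The numbers $\lambda$ are its \emph{exponents}. We denote by $\mathcal Q$ the space of real exponential polynomials $k\in\mathcal H$ such that $Lk=0$ and whose exponents have negative real parts. These are the finite sums of decaying gravitational quasinormal modes, of both parities. We first check that some of them are very weakly damped.

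\begin{theorem}\label{linear}
For every large integer $\ell$ there exists a mode $k_\ell=\re(e^{\lambda_\ell v}f_\ell)\in\mathcal Q$ of angular momentum $\ell$ such that $\mathsf t(k_\ell)\neq0$ and
\[
\re\lambda_\ell<0,\qquad \lambda_\ell=i(\ell+2)+o(1)\quad(\ell\to\infty).
\]
\end{theorem}

This is the analogue of a weak form of Gannot's theorem \cite{Ga} for scalar fields; gravitational quasimodes were constructed in \cite{GH3}. Our main result is the following.

\begin{theorem}\label{ringdown}
Let $M>0$ and $k\in\mathcal Q$, and let $\gamma>0$ be such that the exponents of $k$ satisfy $\re\lambda<-\gamma$. There exist real exponential polynomials $h_1=k,h_2,h_3,\dots$ in $\mathcal H$, the exponents of $h_n$ being sums of $n$ exponents of $k$, and reflecting solutions $\bar g_\eps$, $|\eps|\le\eps_0$ with $\eps_0>0$, such that for all $N\ge2$, $m\ge0$ and $t_0\ge0$,
\begin{equation}\label{expansion}
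\Big\|\bar g_\eps-\bar g_0-\sum_{n<N}\eps^nh_n\Big\|_{C^m(\{t\ge t_0\})}\le C_{m,N}\,\eps^2e^{-N\gamma t_0}.
\end{equation}
Their stress tensors satisfy, with all derivatives,
\begin{equation}\label{stress}
\sT_\eps=\sT_0+\eps\,\mathsf t(k)+O(\eps^2e^{-2\gamma t}).
\end{equation}
If $k=k_\ell$ and $\eps\ne0$, the solution never becomes stationary: for any $t_0$, no Killing field of $x^{-2}\bar g_\eps$ on $\{t>t_0\}$ is timelike at $\cI$.
\end{theorem}

No symmetry or non-resonance condition is assumed. The tensors $h_2,h_3,\dots$ are the quadratic and higher order quasinormal modes of the physics literature, and resonances only produce powers of $v$. To our knowledge, these are the first reflecting solutions which settle down to $g_0$ without becoming stationary. By superposing infinitely many modes, we can also leave the exponential regime.

\begin{theorem}\label{slow}
For every $M>0$, $m\ge0$ and $\delta>0$ there exists a reflecting solution $\bar g$ such that $\|\bar g-\bar g_0\|_{C^m(\cM)}<\delta$, all derivatives of $\bar g-\bar g_0$ tend to zero uniformly as $t\to\infty$, and
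\[
\limsup_{t\to\infty}\ \frac1t\log\|\sT(t)-\sT_0\|_{L^\infty(S^2)}=0.
\]
\end{theorem}

Subexponential decay was observed numerically for planar black holes in \cite{CS}. We stress that our solutions are special. They do not decide the stability of $g_0$, we make no uniqueness claim, and we do not treat rotating final states.

The blueshift is avoided by solving backwards only for an error which decays faster than every exponential. The technique of correcting a high order expansion in decaying exponentials by a quasilinear iteration from $t=\infty$ is that of Rousset and Tzvetkov \cite{RT}, and goes back to \cite{Gr,DM}. For the Einstein equations, Hintz \cite{Hi} corrected formal solutions backwards from the de Sitter conformal boundary. Here the difficulties are the timelike boundary and the constraints. We handle the first with a version of Friedrich's boundary-adapted system \cite{Fr} in a gauge suited to long times, and the second with R\'acz's hyperbolic form of the constraints \cite{Ra} on $\Sigma$.

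Section \ref{s2} treats the linearized equations and proves Theorem \ref{linear}. Theorem \ref{ringdown} is proved in Section \ref{s3}, and Theorem \ref{slow} in Section \ref{s4}.

\section{Proof of the linear theorem}\label{s2}
For $g=x^{-2}\bar g$, set $E(\bar g)=\Ric(g)+3g$. With all operators taken with respect to $\bar g$,
\begin{equation}\label{conf}
E(\bar g)=\Ric(\bar g)+2x^{-1}\operatorname{Hess}x+\big(x^{-1}\Box x-3x^{-2}(|dx|^2-1)\big)\bar g.
\end{equation}
In this section we use the coordinates $(v,x)$. A prime stands for $\partial_x$, a dot for $\partial_v$, and $\nabla$, $\dv$ refer to $\sigma$. We write $\mathcal SU$ for the trace-free part of $\nabla_{(A}U_{B)}$.

For $h\in\mathcal H$, only the Hessian contributes to the $xx$ component, and
\begin{equation}\label{Lxx}
(Lh)_{xx}=2x^{-1}h_{vx}'.
\end{equation}
Assume now that $h_{vx}=0$, and set $a=h_{vv}$, $U_A=h_{vA}$, $H_{AB}=h_{AB}$. Since $\bar g_0$ is a product metric, the variations of the terms of \eqref{conf} are easily computed:
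\begin{align*}
\delta\Ric_{xA}&=\tfrac12(\dv H'-U'')_A,\qquad \delta(\operatorname{Hess}x)_{xA}=\tfrac12U_A',\\
\delta\Ric_{AB}&=-\nabla_{(A}U'_{B)}+\tfrac12\sigma_{AB}\dv\dv H+H_{AB}-\tfrac12(FH'-2\dot H)'_{AB},\\
\delta(\operatorname{Hess}x)_{AB}&=\nabla_{(A}U_{B)}+\tfrac12(FH'-\dot H)_{AB}.
\end{align*}
The scalar factor in \eqref{conf} equals $-1$ at $\bar g_0$, and its variation is $(\dv U-a')/x+3a/x^2$. This gives the linearized Bondi equations
\begin{align}
-2(Lh)_{x\cdot}&=U''-\tfrac2xU'-\dv H',\label{LxA}\\
-2(Lh)^{\rm tf}&=(FH'-2\dot H)'-\tfrac2x(FH'-\dot H)+2\mathcal S\big(U'-\tfrac2xU\big),\label{Ltf}\\
\sigma^{AB}(Lh)_{AB}&=-2x^2(a/x^3)'-\dv\big(U'-\tfrac4xU\big)+\dv\dv H,\label{Ltr}
\end{align}
where $(Lh)^{\rm tf}$ is the trace-free part of $(Lh)_{AB}$. Next, let $n=-\partial_v+F\partial_x$ be the gradient of $x$. Modulo $O(x^3)$,
\[
\delta\Ric(n,\partial_v)=\tfrac12\dv U',\qquad \delta\Ric(n,\partial_A)=\tfrac12(\dv H'+\nabla a'-\dot U')_A,
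\]
while $\delta(\operatorname{Hess}x)(n,\cdot)=-\frac12da+O(x^4)$ on $\partial_v$ and $\partial_A$. Denoting coefficients of $x^3$ by the index $3$, we find that $(Lh)(n,\partial_v)$ and $(Lh)(n,\partial_A)$ are $O(x^3)$ if and only if
\begin{equation}\label{cons}
\dot a_3=\tfrac32\dv U_3,\qquad \dot U_3=\dv H_3+\tfrac13\nabla a_3.
\end{equation}

\begin{lemma}\label{solve}
Let $S=O(x^4)$ be an exponential polynomial satisfying the Bianchi identity $\dv_{g_0}(S-\frac12(\operatorname{tr}_{g_0}S)g_0)=0$. There exists an exponential polynomial $h\in\mathcal H$, whose exponents are among those of $S$, such that $Lh=S$. It can be chosen to depend linearly on $S$, and to be real if $S$ is real.
\end{lemma}

\begin{proof}
The tensors $Lh$ satisfy the Bianchi identity, and $Lh=O(x^4)$ when $h=O(x^6)$. By integrating \eqref{Lxx} for $h_{vx}$ and then \eqref{LxA} for $U$, with solutions which are $O(x^6)$, we reduce to the case $S_{xx}=S_{xA}=0$. We then take $h_{vx}=0$.

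It suffices to solve the three equations corresponding to \eqref{LxA}--\eqref{Ltr}, together with \eqref{cons}. Indeed, $G=Lh-S$ then has $G_{xx}=G_{xA}=G_{AB}=0$. The $x$, $A$ and $v$ components of its Bianchi identity give successively
\[
G_{vx}=0,\qquad (x^{-2}G_{vA})'=0,\qquad (x^{-2}G_{vv})'=x^{-2}\nabla^AG_{vA}.
\]
By \eqref{cons}, $G_{vA}$ and $G_{vv}$ are $O(x^3)$. Hence $G=0$.

Once $U$ and $H$ are known, \eqref{Ltr} determines a smooth $a=O(x^3)$ with arbitrary $a_3$. We decompose into spherical harmonics. For $\ell\le1$ there are no trace-free tensors and we take $U=H=a_3=0$. For $\ell\ge2$, let $Y$ be a spherical harmonic, $\mu=\ell(\ell+1)$ and $c=\mu-2$. Let $\mathbf Y$ be $\nabla Y$ (even case) or its Hodge dual (odd case), so that $\dv\mathcal S\mathbf Y=-\frac c2\mathbf Y$. Write $S^{\rm tf}=\mathsf s\,\mathcal S\mathbf Y$. The right-hand side of \eqref{LxA} vanishes if we take
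\begin{equation}\label{UH}
U=\Big(\int_0^xx\psi\,dx\Big)\mathbf Y,\qquad H=-\frac2c\Big(\int_0^x(x\psi'-\psi)\,dx\Big)\mathcal S\mathbf Y,\qquad\psi|_{x=0}=0,
\end{equation}
and both tensors are $O(x^3)$. Let $\mathcal A\,\mathcal S\mathbf Y$ be the right-hand side of \eqref{Ltf}. Using $xF'-2F=-2-2Mx^3$ and $F''=2-12Mx$, one finds
\[
c\,(x\mathcal A)'=-2x^2(\mathcal R\psi)',\qquad \mathcal R\psi=(F\psi'-2\dot\psi)'-V\psi,\qquad V=\mu-6Mx.
\]
This is the Regge--Wheeler operator. Moreover, with $\rho=\mathcal R\psi|_{x=0}$, we have $U_3=\frac13\psi'|_{x=0}\mathbf Y$ and $\dv H_3-\dot U_3=\frac16\rho\mathbf Y$. We take $a_3=0$ in the odd case and $a_3=-\frac12\rho Y$ in the even case. The equations $\mathcal A=-2\mathsf s$ and \eqref{cons} then become
\begin{equation}\label{RW}
\mathcal R\psi=\rho(v)+f,\qquad\psi|_{x=0}=0,\qquad
\begin{cases}\rho=0&\text{(odd)},\\ \dot\rho=\mu\,\psi'|_{x=0}&\text{(even)},\end{cases}
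\end{equation}
where $f=c\int_0^xx^{-2}(x\mathsf s)'dx$ is smooth and vanishes at $x=0$.

Replace $\partial_v$ by $\lambda$, and call the resulting operator $\mathcal R_\lambda$. Its only singular point is $x_+$, which is regular singular. In the recursion for the Taylor series at $x_+$, the $j$-th coefficient of $\psi$ is multiplied by $-2j(\kappa j+\lambda)$. After subtraction of a Taylor polynomial of high degree, the remainder solves a Volterra equation depending holomorphically on $\lambda$. Hence, for $\lambda\notin\{-\kappa,-2\kappa,\dots\}$, the equation $\mathcal R_\lambda\psi=\rho+f$ has a unique smooth solution on $[0,x_0]$ with given $\psi(x_+)$, and this solution is meromorphic in $\lambda\in\mathbb C$.

The two remaining conditions in \eqref{RW} form a meromorphic $2\times2$ linear system for $(\psi(x_+),\rho)$. It is invertible for large real $\lambda$. Indeed, for a real solution with $f=0$, multiplication by $\psi'$ gives
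\[
\tfrac12\psi'(0)^2+\int_0^{x_+}\big(2\lambda-\tfrac12F'\big)\psi'^2=-\int_0^{x_+}V\psi\psi'-\rho\,\psi(x_+).
\]
Since $\psi(0)=0$ and $|\rho|\le\mu|\psi'(0)|/\lambda$, this forces $\psi(x_+)=\rho=0$ when $\lambda$ is large.

For a source $f=f(x)$ we therefore get a solution $(\psi_\lambda,\rho_\lambda)$ which is meromorphic in $\lambda$. The residue at $\lambda_0$ of
\[
j!\,(\lambda-\lambda_0)^{-j-1}e^{\lambda v}(\psi_\lambda,\rho_\lambda)
\]
solves \eqref{RW} with source $v^je^{\lambda_0v}f(x)$, and is a polynomial in $v$ times $e^{\lambda_0v}$. The construction is linear, and for real $S$ we take the real part.
\end{proof}

We can now prove Theorem \ref{linear}. Let $\phi$ be the smooth solution of $\mathcal R_\lambda\phi=0$ with $\phi(x_+)=1$. We look for a zero of $\phi(0)$ of the form $\lambda=i\sqrt\mu+\zeta$, with $\zeta$ in a small fixed disc centred at $3i/2$. Fix
\[
\frac1{3M}<x_1<x_2<\frac1{2M}<x_+.
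\]
We have $F'<0$ on $[x_1,x_+]$, and
\[
\big(F|\phi'|^2-V|\phi|^2\big)'=(4\re\lambda-F')|\phi'|^2+6M|\phi|^2.
\]
If the disc is small and $\ell$ is large, integration over $[x_1,x_+]$ gives $\phi(x_1)\neq0$ and $\int_{x_1}^{x_+}|\phi'|^2\le C\mu|\phi(x_1)|^2$. In particular,
\begin{equation}\label{poly}
|\phi(x_2)|\le C\sqrt\mu\,|\phi(x_1)|.
\end{equation}

Set $s=\int_0^xdx/F$ and $\varphi=e^{-\lambda s}\phi$. Then $\varphi_{ss}=(FV+\lambda^2)\varphi$. Since $F-1=x^2(1-2Mx)$, there is $c_1>0$ such that, on $[0,s(x_2)]$,
\[
(|\varphi|^2)_{ss}\ge2\re(FV+\lambda^2)\,|\varphi|^2\ge(c_1\mu s^2-C\sqrt\mu)\,|\varphi|^2.
\]
If $(|\varphi|^2)_s$ were nonnegative at $s(x_1)$, the ratio $|\phi(x_2)/\phi(x_1)|$ would be exponentially large in $\sqrt\mu$, contradicting \eqref{poly}. By convexity, $|\varphi|$ is thus decreasing on $[z_0\mu^{-1/4},s(x_1)]$ for a large constant $z_0$.

The functions $z\mapsto\varphi(\mu^{-1/4}z)/\varphi(\mu^{-1/4}z_0)$ are therefore holomorphic in $\zeta$ and bounded by $1$ on $[z_0,\mu^{1/4}s(x_1)]$. By compactness they converge locally uniformly, as $\ell\to\infty$, to the unique bounded solution of
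\[
\varphi_{zz}=(z^2+2i\zeta)\varphi,\qquad z\ge0,\qquad\varphi(z_0)=1.
\]
For $\zeta=3i/2$ this solution is a multiple of $ze^{-z^2/2}$, so it vanishes at $z=0$. It does not vanish there when $\re\zeta\neq0$, because the harmonic oscillator has real spectrum. By Hurwitz's theorem, $\phi(0)$ has a zero $\lambda_\ell=i\sqrt\mu+3i/2+o(1)=i(\ell+2)+o(1)$.

At this zero, $\varphi(0)=0$ and $\varphi\sim e^{-\lambda_\ell s}$ as $s\to\infty$. If $\re\lambda_\ell>0$, then $-\lambda_\ell^2$ is a non-real eigenvalue of a self-adjoint operator. If $\re\lambda_\ell=0$, the constant $\operatorname{Im}(\bar\varphi\varphi_s)$ is zero at $s=0$ and nonzero at infinity. Both are impossible, so $\re\lambda_\ell<0$. Let $k_\ell$ be the real part of the odd tensor \eqref{UH} associated with $\psi=e^{\lambda_\ell v}\phi$. Then $Lk_\ell=0$, and $\mathsf t(k_\ell)\ne0$ because $\phi'(0)\neq0$. Theorem \ref{linear} is proved.

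\section{Proof of the ringdown theorem}\label{s3}
We first look for a formal solution $\bar g_0+\sum_{n\ge1}\eps^nh_n$ with $h_1=k$. The coefficient of $\eps^n$ in $E$ is $Lh_n-S_n$, where $S_n$ is a sum of products of at least two of the tensors $h_1,\dots,h_{n-1}$ and their derivatives. By \eqref{conf}, each product contains in total at most two derivatives or factors $1/x$. Hence $S_n=O(x^4)$. If the coefficients of lower order vanish, the contracted Bianchi identity at order $n$ shows that $S_n$ satisfies the assumption of Lemma \ref{solve}. This defines $h_n=h_n[k]$ by induction. It is a homogeneous polynomial of degree $n$ in $k$, and its exponents are sums of $n$ exponents of $k$.

We call a function \emph{rapidly decreasing} if all its derivatives are $O(e^{-Nt})$ for every $N$. A family $f_\eps$ is \emph{bounded} if each derivative is bounded uniformly in $\eps$. It is \emph{negligible} if
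\[
|\partial^\alpha f_\eps|\le C_{\alpha,N}\,|\eps|^{\nu}e^{-Nt}\qquad\text{for all }\alpha,N.
\]
Here $\nu\geq1$ is fixed; we shall take $\nu=2$ in this section and $\nu=1$ in the next one. By Taylor's formula, if $f_\eps$ is smooth and $xf_\eps$ belongs to one of these classes, then so does $f_\eps$.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We set
\begin{equation}\label{borel}
\tilde h_\eps=\eps k+\sum_{n\ge2}\chi(t-T_n)\,\eps^nh_n,
\end{equation}
where $T_n$ is so large that the first $n$ derivatives of $\chi(t-T_n)h_n$ are bounded by $2^{-n}e^{-n\gamma t}$. Then $\bar g_0+\tilde h_\eps$ satisfies \eqref{expansion}. Comparing with the truncated sums, we see that $x^2E(\bar g_0+\tilde h_\eps)$ is negligible. It remains to remove this error by a negligible correction.

To do so we need a form of \eqref{EVE} which is regular at $x=0$. We use Friedrich's conformal field equations \cite{Fr}, written in terms of a tractor connection \cite{BEG}, and we derive the properties that we need. The indices $a,b,c,d,e$ run over $0,\dots,3$, and $i,j,l$ over $0,1,2$ when they label frames. Consider the bundles
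\[
\mathbb E=\R Z_0\oplus TS^2\oplus\R Z_3,\qquad\mathbb V=\R X\oplus\mathbb E\oplus\R\uX.
\]
Here $Z_1,Z_2$ is a local orthonormal frame of $TS^2$, $\langle Z_a,Z_b\rangle=\operatorname{diag}(-1,1,1,1)$, and $X,\uX$ are null, orthogonal to $\mathbb E$, with $\langle X,\uX\rangle=1$. A metric connection on $\mathbb V$ has the form
\[
DX=\theta^aZ_a+\fb X,\qquad DZ_a=\omega^b{}_aZ_b+p_aX-\theta_a\uX,\qquad D\uX=-p^aZ_a-\fb\uX.
\]
We require that the unit vector $I=Z_3+x\uX$ be parallel, which means that
\begin{equation}\label{DI}
\theta^3=dx-x\fb,\qquad\omega^{i3}=xp^i,\qquad p^3=0.
\end{equation}
A \emph{configuration} is a pair $u=(D,\sW)$, where $D$ is such a connection and $\sW$ is a field of algebraic Weyl tensors on $\mathbb E$, both smooth on $\cM$. Configurations form an affine space, with coordinates $(\theta^i,\fb,p^i,\omega^{ij},\sW)$. We only consider those for which $\theta$ is a coframe, and we set $\bar g=\theta^a\theta_a$. By \eqref{DI}, the dual frame satisfies
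\begin{equation}\label{ex}
e_a(x)=\delta_a^3+x\,\fb(e_a).
\end{equation}

For $x>0$, the vectors $y=X/x-I$ and $\tilde Z_a=Z_a-\delta^3_aX/x$ form an orthonormal basis of $I^\perp$, with $\langle y,y\rangle=-1$. We have
\begin{equation}\label{phys}
Dy=\tilde\theta^a\tilde Z_a,\qquad D\tilde Z_a=\tilde\omega^b{}_a\tilde Z_b+\tilde\theta_ay,
\end{equation}
where $\tilde\theta^a=\theta^a/x$ and $\tilde\omega^{ab}=\omega^{ab}-(\theta^a\delta^b_3-\theta^b\delta^a_3)/x$. Let $R^D$ be the curvature of $D$, and let $\nabla=d^\omega+3\fb$ act on the components of $\sW$. We define
\begin{gather*}
\sW^{ab}=\tfrac12\sW^{ab}{}_{cd}\,\theta^c\wedge\theta^d,\qquad\Phi=x\sW^{ab}\,\tilde Z_a\langle\tilde Z_b,\cdot\rangle,\\
\cZ=R^D-\Phi,\qquad\cB^{ab}=\tfrac12\nabla\sW^{ab}{}_{cd}\wedge\theta^c\wedge\theta^d.
\end{gather*}
These forms are smooth up to $x=0$, because $\sW^{33}=0$. By \eqref{phys}, the components of $R^D$ in the basis $(y,\tilde Z_a)$ are the torsion of $\tilde\omega$ and the forms $\tilde R^{ab}+\tilde\theta^a\wedge\tilde\theta^b$, where $\tilde R$ is the curvature of $\tilde\omega$. Thus \emph{$\cZ=0$ if and only if $\tilde\omega$ is the Levi-Civita connection of $g=x^{-2}\bar g$, this metric solves \eqref{EVE}, and $x\sW$ is the Weyl tensor of $\bar g$.}

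Conversely, a coframe $\theta$ with Levi-Civita connection $\bar\omega$ defines for $x>0$ a configuration $u(\theta)$, through
\begin{equation}\label{utheta}
\fb=\frac{dx-\theta^3}x,\qquad\omega^{ab}=\bar\omega^{ab}-\fb^b\theta^a+\fb^a\theta^b,\qquad p^i=\frac{\omega^{i3}}x,\qquad\sW=\frac{W(\bar g)}x.
\end{equation}
Its $\tilde\omega$ is the Levi-Civita connection of $g$. Hence its forms $\cZ$ and $\cB$ are linear in $E(\bar g)$ and its first derivatives, with coefficients which are smooth after multiplication by a power of $x$.

For $\bar g_0$ we complete the frame of the sphere by
\[
\theta^0=dx+\tfrac12(F+1)dv,\qquad\theta^3=dx+\tfrac12(F-1)dv.
\]
Then $\fb$ and $\bar\omega^{i3}$ are $O(x)$, so the connection $D_0$ given by \eqref{utheta} is smooth. For a small $h=O(x^3)$, we multiply this coframe by the square root of $\bar g_0^{-1}(\bar g_0+h)$, and we denote the resulting configuration by $u[h]$. We also write $u_0=u[0]$. The coframe changes by $O(x^3)$, hence $D-D_0=O(x)$.

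The metric $\bar g_0+h$ differs by $2Mx^3dv^2+h=x^3\mathsf m+O(x^4)$ from the conformally flat metric with $M=0$. Modulo $O(x^2)$, this only changes the curvature components $R_{i3j3}$, by $-3x\mathsf m_{ij}$. Taking the Weyl part, we see that $u[h]$ is smooth on $\cM$ and that
\begin{equation}\label{Wbdry}
\sW_{3ijl}=0,\qquad-\tfrac23\sW_{i3j3}\theta^i\theta^j=\sT_0+\mathsf t(h)\qquad\text{on }\cI.
\end{equation}

We say that a configuration is \emph{reflecting} if $\sW_{3ijl}=0$ on $\cI$ and if $D$ and $D_0$ have the same pullback to $\cI$. Every $u[h]$ is reflecting, and a reflecting configuration with $\cZ=0$ gives a reflecting solution. The main step of the proof is the following statement.

\begin{proposition}\label{correct}
There exists $\delta_0>0$ with the following property. Let $u_\eps$ be a bounded family of reflecting configurations such that $\|u_\eps-u_0\|_{C^1(\cM)}\le\delta_0$ and $(\cZ,\cB)(u_\eps)$ is negligible. Then, for small $\eps$, there exist reflecting configurations $\hat u_\eps$ with $\cZ(\hat u_\eps)=0$ such that $\hat u_\eps-u_\eps$ is negligible.
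\end{proposition}

We need two lemmas. In the first one, $O(f)$ denotes an expression linear in $f$, without derivatives of $f$, whose coefficients depend smoothly on $u$ and its first derivatives up to $x=0$.

\begin{lemma}\label{bianchi}
Every configuration satisfies $D\cZ=O(\cZ,\cB)$ and $d^\omega\cB=O(\cZ,\cB)$. Moreover, $\cZ=0$ implies $\cB=0$.
\end{lemma}

\begin{proof}
The first Bianchi identity for $\sW$ and for its dual reads
\begin{equation}\label{alg}
\theta_a\wedge\sW^{ab}=0,\qquad\theta^a\wedge\sW^{cb}+\theta^b\wedge\sW^{ac}=\theta^c\wedge\sW^{ab}.
\end{equation}
Set $\Theta^a=d^\omega\theta^a-\fb\wedge\theta^a$ and let $R^{ab}$ be the curvature of $\omega$. Then
\begin{gather*}
\cZ X=\Theta^aZ_a+(d\fb-\theta^a\wedge p_a)X,\\
\langle\cZ Z^b,Z^a\rangle=R^{ab}+\theta^a\wedge p^b-\theta^b\wedge p^a-x\sW^{ab}.
\end{gather*}
By \eqref{alg} with $c=3$ and by \eqref{DI},
\[
d^{\tilde\omega}(x\sW^{ab})=x\,d^\omega\sW^{ab}+(dx-\theta^3)\wedge\sW^{ab}=x(d^\omega+\fb\wedge)\sW^{ab}.
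\]
Moreover,
\begin{equation}\label{dW}
(d^\omega+\fb\wedge)\sW^{ab}=\cB^{ab}+\sW^{ab}{}_{cd}\,\Theta^c\wedge\theta^d.
\end{equation}
The terms containing $y$ in $D\Phi$ vanish by \eqref{alg}. Since $DR^D=0$, we get
\[
D\cZ=-x\big(\cB^{ab}+\sW^{ab}{}_{cd}\,\Theta^c\wedge\theta^d\big)\tilde Z_a\langle\tilde Z_b,\cdot\rangle.
\]
The bracket is antisymmetric in $a,b$, so no negative power of $x$ occurs. This proves the first and the last assertions.

We now apply $d^\omega+\fb\wedge$ to \eqref{dW}. The left-hand side becomes
\[
R^a{}_c\wedge\sW^{cb}+R^b{}_c\wedge\sW^{ac}+d\fb\wedge\sW^{ab}.
\]
Modulo $O(\cZ)$, we may replace $R^{ab}$ by $x\sW^{ab}-\theta^a\wedge p^b+\theta^b\wedge p^a$ and $d\fb$ by $\theta^c\wedge p_c$. The terms quadratic in $\sW$ cancel by antisymmetry. By \eqref{alg}, the others add up to $(p_c\wedge\theta^c+\theta^c\wedge p_c)\wedge\sW^{ab}=0$. On the right-hand side, the only derivative of $\Theta$ is
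\[
d^\omega\Theta^c=R^c{}_e\wedge\theta^e-d\fb\wedge\theta^c+\fb\wedge\Theta^c,
\]
which is $O(\cZ)$ by the same substitution.
\end{proof}

The second lemma solves hyperbolic systems from $t=\infty$. From now on we use the coordinates $(t,x)$. Let $\Gamma_0=\partial_t$, $\Gamma_1=x\partial_x$, and let $\Gamma_2,\Gamma_3,\Gamma_4$ be the covariant derivatives along the rotations of $S^2$. For sections $w$ of a Euclidean tensor bundle over $S^2$, pulled back to $\cM$, consider
\begin{equation}\label{system}
\Pi\,\partial_xw+\sum_jB_j(w)\Gamma_jw+C(w)w=R_\eps,\qquad w|_\cI\in\mathcal K.
\end{equation}
We assume that $B_j$ and $C$ are bounded families of smooth functions of the point and of $w$ in a fixed ball. The $B_j$ are symmetric, $B_0$ is uniformly positive, and so is $\Pi+xB_1$ on $\Sigma$. The matrix $\Pi$ is constant and symmetric, with as many positive as negative eigenvalues, and $\mathcal K$ is a constant maximal isotropic subspace for $\Pi$.

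\begin{lemma}\label{back}
If $R_\eps$ is negligible and vanishes to infinite order on $\Sigma$, then for small $\eps$ the problem \eqref{system} has a negligible solution which vanishes to infinite order on $\Sigma$. The same existence statement holds for symmetric hyperbolic systems on $[0,\infty)\times S^2$, with no boundary conditions.
\end{lemma}

\begin{proof}
We treat \eqref{system}; the second case is obtained by omitting $x$. As in \cite{Gu}, we give the derivative $\Gamma^\alpha\partial_x^j$ the weight $|\alpha|+2j$. Let $\|w\|_{m,\beta}$ be the sum of the $L^2(\cM,e^{2\beta t})$ norms of the derivatives of weight at most $m$. Set $\mathcal P_z=\Pi\partial_x+\sum B_j(z)\Gamma_j$.

Let $w$ be rapidly decreasing, with $w|_\Sigma=0$ and $w|_\cI\in\mathcal K$. In the energy identity there is no term on $\Sigma$ or $\cI$, and the term at $t=0$ has the favourable sign. For $\beta$ large in terms of the Lipschitz norm of $z$, we get
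\begin{equation}\label{L2}
\beta\|w\|_{0,\beta}\le C\|\mathcal P_zw\|_{0,\beta}.
\end{equation}
In the same way, $\beta\|w\|_{0,\beta}\le\|\partial_tw\|_{0,\beta}$ for every rapidly decreasing $w$.

Assume in addition that $w$ vanishes to infinite order on $\Sigma$. We claim that for $m\ge16$, $\|z\|_{m-1,0}\le K$ and $\beta\ge\beta_m(K)$,
\begin{equation}\label{tame}
\beta\|w\|_{m,\beta}\le C_m(K)\big(\|\mathcal P_zw\|_{m,\beta}+\|w\|_{m-1,0}\|z\|_{m,\beta}\big).
\end{equation}
Let $\mathcal N$ be the sum of the last bracket and of $\|w\|_{m,\beta}$. Since $H^3(\cM)\subset L^\infty$, the norm $\|\cdot\|_{m-1,0}$ controls in $L^\infty$ the derivatives of weight at most $(m+1)/2$. Consider the product of a derivative of $B_j(z)$ and a derivative of $w$, each of weight at most $m$, and of total weight at most $m+1$. After use of the chain rule, at most one factor has weight larger than $(m+1)/2$. Such a product is therefore $O(\mathcal N)$ in $\|\cdot\|_{0,\beta}$.

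Write $w=w^{\rm I}+w^{\rm II}$ according to the range and the kernel of $\Pi$. The identity $\Pi\partial_xw=\mathcal P_zw-\sum B_j\Gamma_jw$ shows that
\begin{equation}\label{normal}
\|\Gamma^\alpha\partial_x^jw^{\rm I}\|_{0,\beta}\le C\mathcal N\qquad\text{if }j\ge1,\quad|\alpha|+2j\le m+1.
\end{equation}
We now bound $\beta\|\Gamma^\alpha\partial_x^jw\|_{0,\beta}$ by $C\mathcal N$ for $|\alpha|+2j\le m$. If $j=0$, we apply \eqref{L2} to $\Gamma^\alpha w$, which satisfies the boundary condition. The commutator of $\Gamma^\alpha$ with $\Pi\partial_x$ is controlled by \eqref{normal}, and the other commutators are products as above. If $j\ge1$, the bound for $w^{\rm I}$ follows from \eqref{normal} with one more time derivative. For $w^{\rm II}$, we apply $\Gamma^\alpha\partial_x^j$ to the second block of the system. This block is symmetric, contains only the tangential fields $\Gamma_i$, and produces no term on $\cI$. The terms $\Gamma_i\Gamma^\alpha\partial_x^jw^{\rm I}$ are controlled by \eqref{normal}, so the energy inequality gives the bound. Thus $\beta\|w\|_{m,\beta}\le C\mathcal N$, and \eqref{tame} follows for large $\beta$.

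We use the following standard result \cite{Gu,Se}. Consider a linear symmetric hyperbolic system with smooth coefficients on a compact manifold with boundary, whose boundary matrix has constant rank on each boundary component, with homogeneous maximally dissipative boundary conditions. If the source is smooth and vanishes near the initial time, there is a unique smooth solution vanishing near that time. For the backward evolution, our conditions $w|_\cI\in\mathcal K$ and $w|_\Sigma=0$ are of this type.

Replace $R_\eps$ by $R=(1-\chi(t-T))R_\eps$. Starting from $w_0=0$, define $w_{n+1}$ as the solution, vanishing for large $t$, of
\[
\mathcal P_{w_n}w_{n+1}=R-C(w_n)w_n,\qquad w_{n+1}|_\cI\in\mathcal K,\qquad w_{n+1}|_\Sigma=0.
\]
Since $\Sigma$ is non-characteristic, every $w_n$ vanishes to infinite order on it. As long as $\|w_n\|_{m-1,0}\le K$, \eqref{tame} gives
\[
\beta\|w_{n+1}\|_{m,\beta}\le C_m(K)\big(\|R\|_{m,\beta}+(1+\|w_{n+1}\|_{m-1,0})\|w_n\|_{m,\beta}\big).
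\]
For $m=16$, we fix $K$ small, then $\beta$ large, then $\eps$ so small that $\|R\|_{16,\beta}\le K$. By induction on $n$, we get $\|w_n\|_{16,\beta}\le\|R\|_{16,\beta}$. For $m>16$, the bound at level $m-1$ controls $\|w_n\|_{m-1,0}$ uniformly. Hence $\|w_n\|_{m,\beta}\le\|R\|_{m,\beta}$ for all $n$ and all large $\beta$, with no further restriction on $\eps$.

By \eqref{L2}, the iteration contracts in $\|\cdot\|_{0,\beta}$ for large $\beta$. The limit is a smooth solution, and its bounds are uniform in $T$. We let $T\to\infty$ along a subsequence. The resulting solution satisfies $\|w\|_{m,\beta}\le C_{m,\beta}|\eps|^\nu$ for all $m$ and $\beta$, so it is negligible.
\end{proof}

Inequality \eqref{L2} also gives a uniqueness principle. A rapidly decreasing solution of a homogeneous linear symmetric hyperbolic system, whose coefficients and their first derivatives are bounded, is zero if it produces no boundary terms on $\cI$ and $\Sigma$.

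\begin{proof}[Proof of Proposition \ref{correct}]
We omit the index $\eps$. The number $\delta_0$ is chosen so that the signs used below, which hold for $u_0$, persist uniformly.

\emph{Step 1. The constraints on $\Sigma$.} On $\{x\ge x_+\}$, the assumption on $\cZ$ shows that $u-u(\theta)$ and $E(\bar g)$ are negligible. Let $q$ and $K$ be the metric and the second fundamental form induced by $g$ on $\Sigma$. They satisfy the constraint equations up to negligible errors.

Following \cite{Ra}, let $\mathbf n$ be the unit normal to the spheres $\{t=\text{const}\}$ in $\Sigma$, with $\mathbf nt>0$. Decompose $K$ into $K_{\mathbf{nn}}$, the mixed part $J$, and the trace $\tau$ and trace-free part $\hat K$ of its restriction to the spheres. Set $\varpi=K_{\mathbf{nn}}+\tau/2$. We keep $q$ and $\hat K$ fixed. The Hamiltonian constraint is
\[
2\tau\varpi-\tfrac12\tau^2-2|J|^2=|\hat K|^2-\operatorname{Scal}(q)-6.
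\]
For $g_0$ we have $\tau K_{\mathbf{nn}}=-2(1+Mx_0^3)<0$. The constraint therefore determines $\tau$ as a function of $(\varpi,J)$ and of the point, with $\tau_\varpi=-\tau/K_{\mathbf{nn}}>0$. Up to terms without derivatives of the unknowns, the momentum constraints are $\mathbf n\tau=\dv J$ and $\nabla_{\mathbf n}J=\nabla\varpi$, where $\dv$ and $\nabla\varpi$ are taken on the spheres. They can be written as
\[
\tau_\varpi\,\mathbf n\varpi+\tau_J\cdot\nabla\varpi-\dv J=\cdots,\qquad\nabla_{\mathbf n}J-\nabla\varpi=\cdots.
\]
This system is symmetric hyperbolic. By Lemma \ref{back}, a negligible modification of $K$ solves the constraints exactly.

Keep the lapse and the shift of $g$ with respect to the level sets of $x$. The tangential components of \eqref{EVE} then determine recursively, from the new data, the Taylor coefficients at $x_0$ of the induced metrics. These coefficients differ from those of $g$ by negligible terms. Borel's lemma, in the Fr\'echet space of negligible families, gives a negligible modification $\bar g'$ of $\bar g$ with this Taylor series. The tangential components of $E(\bar g')$ vanish to infinite order on $\Sigma$, and the constraints hold on $\Sigma$. By the contracted Bianchi identity, all of $E(\bar g')$ vanishes to infinite order there.

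Let $\theta'$ be obtained from $\theta$ by the square root of $\bar g^{-1}\bar g'$. Using a cutoff in $x$, we replace $u$ by $u(\theta')$ near $\Sigma$. This change is negligible and does not affect $\cI$. We may thus assume that $(\cZ,\cB)(u)$ vanishes to infinite order on $\Sigma$.

\emph{Step 2. The reduced system.} Let $\xi$ be the vector field $e_0$ of the background. It satisfies $\xi t>0$ and $\xi x=\frac12(1-F)$. Hence it is tangent to $\cI$, and $\xi x>0$ on $\Sigma$. We look for $\hat u=(D+\mathsf a,\hat\sW)$, where the one-form $\mathsf a$ satisfies $\mathsf aI=0$ and $\mathsf a(\xi)=0$. The first part of the reduced system is
\begin{equation}\label{red1}
\iota_\xi\cZ(\hat u)=0.
\end{equation}
Since $R^{D+\mathsf a}=R^D+D\mathsf a+\mathsf a\wedge\mathsf a$, this is a transport equation along $\xi$ for $\mathsf a$. It contains no derivative of $\hat\sW$.

In the rest of the proof, $e_a$, $\nabla$, $\cZ$ and $\cB$ refer to $\hat u$. Let $\Psi_0,\dots,\Psi_4$ be the spinor components of $\hat\sW$. The form $\cB$ is algebraically equivalent to the spinor $\nabla^A{}_{A'}\Psi_{ABCD}$, see \cite{PR}. In a suitable dyad, the components of this spinor are, for $0\le j\le3$,
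\begin{align*}
Q_j&=(\nabla_0+\nabla_3)\Psi_j+(\nabla_1-i\nabla_2)\Psi_{j+1},\\
P_j&=(\nabla_1+i\nabla_2)\Psi_j+(\nabla_0-\nabla_3)\Psi_{j+1}.
\end{align*}
With $P_{-1}=Q_4=0$, the second part of the reduced system is Friedrich's boundary-adapted combination
\begin{equation}\label{red2}
Q_j+P_{j-1}=0,\qquad0\le j\le4.
\end{equation}
Its principal part is the sum of the four Weyl operators acting on the pairs $(\Psi_j,\Psi_{j+1})$. It is therefore symmetric, and its symbol is positive on timelike covectors which are positive on $e_0$. This applies to $dt$, and to $dx$ on $\Sigma$. By \eqref{ex}, the coefficient of $\partial_x$ is the constant matrix $\operatorname{diag}(1,0,0,0,-1)$ plus $x$ times a smooth matrix. On $\cI$ we impose
\begin{equation}\label{bc}
\hat\sW(Z_0+Z_3,Z_A,Z_0+Z_3,Z_B)=\hat\sW(Z_0-Z_3,Z_A,Z_0-Z_3,Z_B),\qquad A,B\in\{1,2\}.
\end{equation}
The two sides represent $\Psi_0$ and $\Psi_4$. Thus \eqref{bc} implies $|\Psi_0|=|\Psi_4|$ and defines a maximal isotropic subspace. It is satisfied by $\sW$, since $\sW_{3ijl}=0$ on $\cI$.

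Consequently \eqref{red1}, \eqref{red2} and \eqref{bc} form a problem of the type \eqref{system} for $w=(\mathsf a,\hat\sW-\sW)$, whose source is linear in $(\cZ,\cB)(u)$. Lemma \ref{back} provides a negligible solution. The forms $\cZ$ and $\cB$ of $\hat u$ are then rapidly decreasing and vanish on $\Sigma$.

\emph{Step 3. The remaining equations.} By \eqref{red1}, Cartan's formula and Lemma \ref{bianchi},
\begin{equation}\label{sub1}
\xi\cZ=O(\cZ,\cB).
\end{equation}
The principal part of $d^\omega\cB$ is nonzero and Lorentz equivariant. By Schur's lemma, it is a nonzero multiple of the divergence of the spinor $\nabla^A{}_{A'}\Psi_{ABCD}$. Lemma \ref{bianchi} therefore gives, for $j=0,1,2$,
\[
(e_0-e_3)Q_{j+1}-(e_1-ie_2)P_{j+1}-(e_0+e_3)P_j+(e_1+ie_2)Q_j=O(\cZ,\cB).
\]
By \eqref{red2}, we have $P_3=0$ and $Q_j=-P_{j-1}$. So $\cB$ is determined by $P=(P_0,P_1,P_2)$, and
\begin{equation}\label{sub2}
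2e_0P_j+(e_1+ie_2)P_{j-1}+(e_1-ie_2)P_{j+1}=O(\cZ,P),\qquad j=0,1,2.
\end{equation}
The system \eqref{sub1}--\eqref{sub2} is symmetric hyperbolic. By \eqref{ex}, all its derivatives are tangent to $\cI$, so it produces no term there. The uniqueness principle gives $\cZ=0$ and $\cB=0$.

\emph{Step 4. The boundary metric.} On $\cI$, set $\mathsf C^{ij}=\frac12\hat\sW^{3i}{}_{ll'}\epsilon^{ll'j}$, where $\epsilon$ is the volume form of the span of $Z_0,Z_1,Z_2$. This tensor is symmetric and trace-free. It is rapidly decreasing, because it vanishes for $\sW$. Since $\omega^{i3}=0$ on $\cI$, the pullback of $\cB^{3i}=0$ reads $e_j\mathsf C^{ij}=O(\mathsf C)$. Condition \eqref{bc} says that $\mathsf C^{AB}$ is pure trace, that is, $\mathsf C^{AB}=\frac12\mathsf C^{00}\delta^{AB}$. Hence
\[
e_0\mathsf C^{00}+e_A\mathsf C^{0A}=O(\mathsf C),\qquad2e_0\mathsf C^{0A}+e_A\mathsf C^{00}=O(\mathsf C).
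\]
This system is symmetric hyperbolic, so $\mathsf C=0$. In other words, $\hat\sW_{3ijl}=0$ on $\cI$.

It follows that $\Phi$ pulls back to zero on $\cI$, so the pullback of $D+\mathsf a$ is flat. For the same reason, the pullback of $D_0$, which is that of $D$, is flat. Thus $D\mathsf a+\mathsf a\wedge\mathsf a=0$ on $\cI$. Contracting with $\xi$, we get a homogeneous linear transport equation for the pullback of $\mathsf a$, which must vanish. Therefore $\hat u$ is reflecting.
\end{proof}

We return to Theorem \ref{ringdown}. The configurations $u[\tilde h_\eps]$ defined by \eqref{borel} are reflecting and are $O(\eps)$ close to $u_0$ in every $C^m$. Their forms $\cZ$ and $\cB$ are negligible, because they are smooth and $x^2E(\bar g_0+\tilde h_\eps)$ is negligible. Proposition \ref{correct} gives reflecting solutions $\bar g_\eps$ which differ from $\bar g_0+\tilde h_\eps$ by a negligible term. This proves \eqref{expansion}, and \eqref{stress} follows from \eqref{Wbdry}.

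Finally, let $k=k_\ell$ and $\eps\neq0$. The construction gives \eqref{stress} for every $\gamma<|\re\lambda_\ell|$, and we take $2\gamma>|\re\lambda_\ell|$. Let $K$ be a Killing field of $x^{-2}\bar g_\eps$ on $\{t>t_0\}$. It is a conformal Killing field of $\bar g_\eps$. Its $2$-jet thus solves a linear differential equation along curves, with coefficients smooth up to $x=0$, and $K$ extends smoothly to $\cI$. The identity $\mathcal L_K\bar g_\eps=2x^{-1}(Kx)\bar g_\eps$ shows that it is tangent to $\cI$. Its restriction is a conformal Killing field of $-dt^2+\sigma$, hence is $2\pi$-periodic in $t$, and the invariance of the Weyl tensor gives
\[
\mathcal L_K\sT_\eps+\tfrac13(\dv K)\sT_\eps=0.
\]
Letting $t\to\infty$ by steps of $2\pi$, we get the same equation for $\sT_0$. Since $|\sT_0|^2$ is a nonzero constant, $\dv K=0$. So $K=c\,\partial_t+\Omega$ on $\cI$, where $c$ is a constant and $\Omega$ is a rotation. By \eqref{stress}, $\mathcal L_K\mathsf t(k_\ell)=0$. Since $\mathcal L_\Omega$ is skew-adjoint on $S^2$, this forces $c\re\lambda_\ell=0$. Hence $c=0$, and $K$ is not timelike at $\cI$. The proof of Theorem \ref{ringdown} is complete.

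\section{Proof of the slow decay theorem}\label{s4}
Let $k\in\mathcal Q$. A \emph{Borel sum} of $k$ is a series $\tilde h=\sum_{n\ge1}\chi(t-T_n)h_n[k]$ in which the $T_n$ are so large that $\tilde h$ is small and asymptotic to $\sum h_n[k]$, with all derivatives. Two such sums differ by a rapidly decreasing tensor. We say that a configuration $u$ \emph{rings with} $k$ if it is reflecting, $\cZ(u)=0$, $\|u-u_0\|_{C^1}<\delta_0$, and $u-u[\tilde h]$ is rapidly decreasing. For instance, $u_0$ rings with $0$. The next lemma adds a mode to an existing solution.

\begin{lemma}\label{add}
Let $k_*,k\in\mathcal Q$ and assume that $u_*$ rings with $k_*$. For small $\eps$, there exists $\hat u_\eps$ which rings with $k_*+\eps k$ and satisfies $\|\hat u_\eps-u_*\|_{C^m(\cM)}\le C_m|\eps|$ for every $m$.
\end{lemma}

\begin{proof}
The tensors $h_n[k_*+\eps k]$ are polynomials in $\eps$. We can therefore choose Borel sums $\tilde h_\eps$ of $k_*+\eps k$ with the same $T_n$ for all $|\eps|\le1$, whose expansions may be differentiated in $\eps$. Then $(\cZ,\cB)(u[\tilde h_\eps])$ and its derivative in $\eps$ are rapidly decreasing, uniformly in $\eps$. Set
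\[
u'_\eps=u_*+u[\tilde h_\eps]-u[\tilde h_0].
\]
This configuration is reflecting and is $O(\eps)$ close to $u_*$ in every $C^m$. It differs from $u[\tilde h_\eps]$ by a rapidly decreasing term which does not depend on $\eps$. Hence $(\cZ,\cB)(u'_\eps)$ and its derivative in $\eps$ are also uniformly rapidly decreasing. These forms vanish at $\eps=0$ by Lemma \ref{bianchi}, so they are negligible with $\nu=1$. Proposition \ref{correct} gives the result.
\end{proof}

By Theorem \ref{linear}, we can choose $\ell_1,\ell_2,\dots$ such that the numbers $\gamma_j=-\re\lambda_{\ell_j}$ decrease strictly to zero. We construct by induction numbers $\eps_j\ne0$, times $t_j\ge j$, and configurations $u_j$ which ring with $\sum_{i\le j}\eps_ik_{\ell_i}$.

Let $\delta_1>0$ be small. Given $u_{j-1}$, Lemma \ref{add} provides $u_j$, and we take $\eps_j\neq0$ so small that
\begin{equation}\label{small}
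\|u_j-u_{j-1}\|_{C^{m+j}(\cM)}\le2^{-j}\delta_1\min\big(1,e^{-2\gamma_1t_1},\dots,e^{-2\gamma_{j-1}t_{j-1}}\big).
\end{equation}
The mode $k_{\ell_j}$ is the least damped of those present in $u_j$. By \eqref{Wbdry}, the stress tensor of $u_j$ satisfies
\[
\sT_j=\sT_0+\eps_j\mathsf t(k_{\ell_j})+o(e^{-\gamma_jt}).
\]
Since $e^{\gamma_jt}\mathsf t(k_{\ell_j})$ is periodic in $t$ and nonzero, there exists $t_j\ge j$ such that
\begin{equation}\label{lower}
\|\sT_j(t_j)-\sT_0\|_{L^\infty(S^2)}\ge2e^{-2\gamma_jt_j}.
\end{equation}

By \eqref{small}, the sequence $u_j$ converges in every $C^{m'}(\cM)$. Its limit $u$ is reflecting and satisfies $\cZ(u)=0$, so it defines a reflecting solution $\bar g$. If $\delta_1$ is small enough, then $\|\bar g-\bar g_0\|_{C^m}<\delta$. Each $u_j-u_0$ tends to zero with all derivatives as $t\to\infty$, and by uniform convergence so does $u-u_0$.

Finally, the stress tensor of a reflecting configuration is a fixed linear function of $\sW|_\cI$. For small $\delta_1$, \eqref{small} and \eqref{lower} give
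\[
\|\sT(t_j)-\sT_0\|_{L^\infty(S^2)}\ge e^{-2\gamma_jt_j}\qquad\text{for all }j.
\]
Since $t_j\to\infty$ and $\gamma_j\to0$, Theorem \ref{slow} follows.

\begin{thebibliography}{99}
\bibitem{BEG} T. Bailey, M. Eastwood, A. R. Gover, \emph{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. 24 (1994).
\bibitem{BS} I. Bakas, K. Skenderis, \emph{Non-equilibrium dynamics and $AdS_4$ Robinson--Trautman}, arXiv:1404.4824.
\bibitem{BP} J. Bi\v c\'ak, J. Podolsk\'y, \emph{Global structure of Robinson--Trautman radiative space-times with cosmological constant}, Phys. Rev. D 55 (1997).
\bibitem{CS} J. Crump, J. Santos, \emph{After the fluid: subexponential decay in AdS$_4$}, arXiv:2605.18978.
\bibitem{DHR} M. Dafermos, G. Holzegel, I. Rodnianski, \emph{A scattering theory construction of dynamical vacuum black holes}, J. Differential Geom. 126 (2024).
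\bibitem{DHMS} O. Dias, G. Horowitz, D. Marolf, J. Santos, \emph{On the nonlinear stability of asymptotically anti-de Sitter solutions}, Class. Quantum Grav. 29 (2012).
\bibitem{DM} T. Duyckaerts, F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).
\bibitem{EK} A. Enciso, N. Kamran, \emph{Lorentzian Einstein metrics with prescribed conformal infinity}, J. Differential Geom. 112 (2019).
\bibitem{Fr} H. Friedrich, \emph{Einstein equations and conformal structure: existence of anti-de Sitter-type space-times}, J. Geom. Phys. 17 (1995).
\bibitem{Ga} O. Gannot, \emph{Quasinormal modes for Schwarzschild--AdS black holes: exponential convergence to the real axis}, Comm. Math. Phys. 330 (2014).
\bibitem{GH1} O. Graf, G. Holzegel, \emph{Linear stability of Schwarzschild--anti-de Sitter spacetimes I, II}, arXiv:2408.02251, arXiv:2408.02252.
\bibitem{GH3} O. Graf, G. Holzegel, \emph{Linear stability of Schwarzschild--anti-de Sitter spacetimes III}, arXiv:2410.21994.
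\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Gu} O. Gu\`es, \emph{Probl\`eme mixte hyperbolique quasi-lin\'eaire caract\'eristique}, Comm. Partial Differential Equations 15 (1990).
\bibitem{Hi} P. Hintz, \emph{Black hole gluing in de Sitter space}, Comm. Partial Differential Equations 46 (2021).
\bibitem{HS} G. Holzegel, J. Smulevici, \emph{Quasimodes and a lower bound on the uniform energy decay rate for Kerr--AdS spacetimes}, Anal. PDE 7 (2014).
\bibitem{Ho} G. Hood, \emph{A scattering construction for nonlinear wave equations on Kerr--anti-de Sitter spacetimes}, arXiv:2412.11209.
\bibitem{KM} C. Kehle, G. Moschidis, \emph{Weakly turbulent dynamics on Schwarzschild--AdS black hole spacetimes}, arXiv:2604.12118.
\bibitem{PR} R. Penrose, W. Rindler, \emph{Spinors and space-time}, Vol. 1, Cambridge University Press, 1984.
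\bibitem{Ra} I. R\'acz, \emph{Constraints as evolutionary systems}, Class. Quantum Grav. 33 (2016).
\bibitem{RT} F. Rousset, N. Tzvetkov, \emph{Stability and instability of the KdV solitary wave under the KP-I flow}, Comm. Math. Phys. 313 (2012).
\bibitem{Se} P. Secchi, \emph{Linear symmetric hyperbolic systems with characteristic boundary}, Math. Methods Appl. Sci. 18 (1995).
\end{thebibliography}
\end{document}
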